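\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\numberwithin{equation}{section}

\begin{document}

\title{A linear bound for free $(\Z/p)^r$ actions on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the rank of a group $(\Z/p)^r$, with $p$ odd, that acts freely on $S^{n_1}\times\dots\times S^{n_k}$. If $\lambda$ is the ratio of the average dimension of the spheres to the smallest dimension, then $r\le 23\sqrt\lambda\,k$. Moreover $r\le(1+\varepsilon)k$ once $p$ is large in terms of $\lambda$ and $\varepsilon$ alone. Nothing is assumed about the number of spheres, their parities, or the action on homology. The rank conjecture predicts $r\le k$. We do not prove that inequality, but for bounded $\lambda$ we obtain the predicted order of growth uniformly in $p$, and the predicted constant in the limit $p\to\infty$. The proof combines Smith theory on cyclic powers with Smith theory on the free loop space.
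\end{abstract}

\maketitle

\section{Introduction}

How large can the rank of a finite group be if the group acts freely on a product of $k$ spheres? The rank conjecture says that a free action of $(\Z/p)^r$ on $S^{n_1}\times\dots\times S^{n_k}$ forces $r\le k$ (see e.g.\ \cite{AdemDavis}). The cases of one and two spheres are classical \cite{Smith} \cite{Conner} \cite{Heller}. For $p=2$ the conjecture was recently proved by VandeBogert \cite{VandeBogert}. For odd $p$ it is known when the spheres have equal dimension \cite{Carlsson} \cite{AdemBrowder}, when $p$ exceeds three times the dimension of the product \cite{Hanke}, and when the dimensions are sufficiently large for given differences $n_i-n_j$ \cite{OkutanYalcin}.

Outside these cases one can ask whether $r$ at least grows linearly with $k$. VandeBogert and Walker have announced an inequality which gives $r\le k(p-1)/\log_2p$ (see the introduction of \cite{VandeBogert}). This is linear for each prime, but its constant is unbounded in $p$, while Hanke's theorem applies only to primes beyond a threshold that grows with $k$ and with the dimensions. Our concern here is the range of primes in between. We find a constant that depends on neither $p$, nor $k$, nor the size of the dimensions. It depends only on the ratio
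\[
\lambda=\frac{\text{the average of the $n_i$}}{\text{the smallest of the $n_i$}}.
\]
Circle factors are left out when computing $\lambda$, and $\lambda=1$ if every factor is a circle. So $\lambda\le10$, for instance, whenever all the dimensions lie between $n$ and $10n$ for some $n$.

We start in Section~\ref{section:cohomology} with upper bounds for the Betti numbers of the quotient. Section~\ref{section:powers} gives a lower bound for the Betti numbers of any Borel construction, by iterating a graded form of the VandeBogert--Walker inequality. In Section~\ref{section:loops} we compare the $p^r$ components of the free loop space of the quotient with the single component of contractible loops. This comparison gains a factor of $p^r$, and its cost is measured by the homology of the based loop space, which has polynomial growth of degree $k$. The three estimates are combined in Section~\ref{section:restrictions}, and in Section~\ref{section:linear} we deduce our main result. Logarithms are natural unless a base is shown.

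\begin{mainthm}
Let $p$ be an odd prime, and let $X$ be a finite dimensional free $(\Z/p)^r$-CW complex homotopy equivalent to $S^{n_1}\times\dots\times S^{n_k}$, with all $n_i\ge1$. Then
\[
r\le 23\sqrt\lambda\,k.
\]
If $p>33\lambda\log p$, then also
\[
r\le\frac{\log p+\log(2700\lambda)}{\log p-\log(33\lambda\log p)}\,k.
\]
\end{mainthm}

For fixed $\lambda$ the last fraction tends to $1$ as $p\to\infty$. The limit cannot be lowered, since $(\Z/p)^k$ acts freely on any product of $k$ odd dimensional spheres. The theorem falls short of the rank conjecture itself. Section~\ref{section:comments} says what is missing, and extends the bounds to iterated spherical fibrations such as Stiefel manifolds.

The use of cyclic powers to bound ranks is due to VandeBogert and Walker. The comparison in Section~\ref{section:loops} is a truncated topological form of the relation between Hochschild homology and its Tate construction studied by Kaledin \cite{Kaledin} and by Lipshitz--Treumann \cite{LipshitzTreumann}. A related comparison, for sublevel sets in the loop space, is used to study closed geodesics in \cite{Geodesics}.

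\section{The cohomology of $(\Z/p)^r$ and of the quotient}
\label{section:cohomology}

Throughout, $p$ is an odd prime, $G=(\Z/p)^r$, and homology and cohomology have coefficients in $\F_p$ unless others are shown. A space $Y$ has \emph{finite type} if each $b_j(Y)=\dim H_j(Y)$ is finite. For such a space, or for a chain complex, we write
\[
b(Y)=\sum_jb_j(Y),\qquad b_{\le a}(Y)=\sum_{j\le a}b_j(Y),\qquad P_Y(T)=\sum_jb_j(Y)T^j.
\]
The Borel construction of a $G$-space $F$ is denoted $F_{hG}$.

Recall that $H^*(BG)=\F_p[t_1,\dots,t_r]\otimes\wedge(s_1,\dots,s_r)$, where $s_i$ is the $i$th coordinate function on $G$ and $t_i$ is its Bockstein. In particular $P_{BG}(T)=(1-T)^{-r}$. We will also use an auxiliary cyclic group $C_p$ of order $p$. Its cohomology is one dimensional in each degree $j\ge0$, and a generator $u\in H^2(BC_p)$ is not a zero divisor.

\begin{lemma}\label{lemma:serre}
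Let $F\to E\to B$ be a fibration, with $B$ path connected and with $F$ and $B$ of finite type. If $\pi_1B$ acts on $H^*(F)$ through a finite $p$-group, then $P_E\le P_BP_F$ coefficientwise.
\end{lemma}

\begin{proof}
The only simple module of a finite $p$-group over $\F_p$ is the trivial one. So the local system $H^j(F)$ has a filtration with $b_j(F)$ quotients, each constant of rank one. In the Serre spectral sequence we therefore have $\dim E_2^{i,j}\le b_i(B)b_j(F)$.
\end{proof}

\begin{proposition}\label{prop:quotient}
Let $X$ be a connected finite dimensional free $G$-CW complex of finite type, with $H^j(X)=0$ for $j>N$. Then $H^j(X/G)=0$ for $j>N$, and
\[
b(X/G)\le b(X)\binom{N+r}{r}.
\]
\end{proposition}

\begin{proof}
Let $n$ be the largest degree with $H^n(X/G)\ne0$. Using a composition series, we see that $H^{n+1}(X/G;J)=0$, where $J$ is the augmentation ideal of $\F_pG$. Hence $H^n(X)=H^n(X/G;\F_pG)$ surjects onto $H^n(X/G)$, and $n\le N$. Now Lemma~\ref{lemma:serre}, applied to $X\to X_{hG}\to BG$, gives
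\[
b(X/G)=b_{\le N}(X_{hG})\le b(X)\,b_{\le N}(BG)=b(X)\binom{N+r}{r}.\qedhere
\]
\end{proof}

\section{Cyclic powers and a lower bound}
\label{section:powers}

Lemma~\ref{lemma:serre} bounds the cohomology of a Borel construction from above. The following bound goes in the other direction. It is effective for those $T$ at which $P_F(T)$ is small.

\begin{theorem}\label{thm:lower}
Let $F$ be a path connected $G$-space of finite type, and let $B=F_{hG}$. If $0<T<1$ and $P_F(T)<\infty$, then
\begin{equation}\label{eq:step}
\left(\frac{1-T^{2p}}{1-T^2}\right)^rP_B(T^p)\le P_B(T)\,P_F(T)^{p-1},
\end{equation}
and
\begin{equation}\label{eq:lower}
P_B(T)\ge(1-T^2)^{-r}\prod_{j\ge0}P_F\bigl(T^{p^j}\bigr)^{-(p-1)}.
\end{equation}
\end{theorem}

For the proof we may replace $F$ by a $G$-CW approximation of $EG\times F$, so that the action is free and $B=F/G$. Let $W=F^p/G$, where $G$ acts diagonally. A generator $g$ of $C_p$ acts on $F^p$, and hence on $W$, by
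\[
g(x_0,\dots,x_{p-1})=(x_1,\dots,x_{p-1},x_0).
\]

We use two kinds of classes in $H^*(W_{hC_p})$. First, the principal $G$-bundle $(F^p)_{hC_p}\to W_{hC_p}$ gives classes $\tilde t_1,\dots,\tilde t_r$ pulled back from $t_1,\dots,t_r$. Second, each homogeneous $\alpha\in H^*(B)$ has a Steenrod external power in $H^{p|\alpha|}((B^p)_{hC_p})$. By \cite[Chapter VII]{Steenrod}, its restriction along the diagonal to $BC_p\times B$ has the form
\begin{equation}\label{eq:steenrod}
\nu_\alpha\,u^{(p-1)|\alpha|/2}\otimes\alpha+\bigl(\text{terms in }H^*(BC_p)\otimes H^{>|\alpha|}(B)\bigr),\qquad\nu_\alpha\in\F_p^\times.
\end{equation}
Let $\tilde\alpha$ be the pullback of this external power along the $C_p$-map $W\to B^p$.

\begin{lemma}\label{lemma:independent}Let $\alpha$ run through a homogeneous basis of $H^*(B)$, and let $I$ run through $\{0,\dots,p-1\}^r$. The classes $\tilde t^{\,I}\tilde\alpha$ are linearly independent over $H^*(BC_p)$.
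\end{lemma}

\begin{proof}
For $v\in G$, with coordinates $v_1,\dots,v_r\in\F_p$, consider the $G$-map
\[
F\to F^p,\qquad x\mapsto(x,vx,\dots,v^{p-1}x).
\]
On its image $g$ acts as $v$ does. So the induced map $B\to W$ lands in the $C_p$-fixed set, and gives a map $j_v:BC_p\times B\to W_{hC_p}$. The pullback of our principal $G$-bundle along $j_v$ is $EC_p\times_{C_p}F$, with $g$ acting on $F$ by $v$. Since $G$ is abelian, this is the sum of the bundle $F\to B$ and the bundle on $BC_p$ associated to $g\mapsto v$. With a suitable choice of $u$, independent of $v$, we get $j_v^*\tilde t_i=v_iu\otimes1+1\otimes t_i$. Together with \eqref{eq:steenrod} this gives
\[
j_v^*(\tilde t^{\,I}\tilde\alpha)\equiv\nu_\alpha\,v_1^{I_1}\cdots v_r^{I_r}\,u^{|I|+(p-1)|\alpha|/2}\otimes\alpha
\]
modulo $H^*(BC_p)\otimes H^{>|\alpha|}(B)$, with the convention $0^0=1$.

Suppose that $\sum c_{I,\alpha}\tilde t^{\,I}\tilde\alpha=0$ is a nontrivial finite relation with $c_{I,\alpha}\in H^*(BC_p)$. Choose $\alpha$ of least degree such that some $c_{I,\alpha}$ is nonzero. Apply $j_v^*$, take the coefficient of $\alpha$, and cancel $\nu_\alpha u^{(p-1)|\alpha|/2}$. We obtain
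\[
\sum_Iv_1^{I_1}\cdots v_r^{I_r}\,c_{I,\alpha}u^{|I|}=0\qquad\text{for every }v\in G.
\]
The monomials $v_1^{I_1}\cdots v_r^{I_r}$ form a basis for the functions $G\to\F_p$. Hence $c_{I,\alpha}u^{|I|}=0$ for every $I$, and so $c_{I,\alpha}=0$. This contradicts the choice of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The first projection $W\to B$ is a bundle with fiber $F^{p-1}$ and structure group $G$. We apply Lemma~\ref{lemma:serre} to it and to $W\to W_{hC_p}\to BC_p$. Since $\tilde t^{\,I}\tilde\alpha$ has degree $2|I|+p|\alpha|$, Lemma~\ref{lemma:independent} then gives the coefficientwise inequalities
\[
\frac1{1-T}\left(\frac{1-T^{2p}}{1-T^2}\right)^rP_B(T^p)\le P_{W_{hC_p}}(T)\le\frac1{1-T}\,P_B(T)\,P_F(T)^{p-1}.
\]
These series converge at the given $T$, because $P_B\le(1-T)^{-r}P_F$. This proves \eqref{eq:step}.

Put $\phi(T)=(1-T^2)^rP_B(T)$, so that \eqref{eq:step} reads $\phi(T^p)\le\phi(T)P_F(T)^{p-1}$. By induction,
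\[
\phi\bigl(T^{p^n}\bigr)\le\phi(T)\prod_{j=0}^{n-1}P_F\bigl(T^{p^j}\bigr)^{p-1}.
\]
The left side tends to $\phi(0)=1$, and \eqref{eq:lower} follows.
\end{proof}

The inequality of VandeBogert and Walker is the limiting case of \eqref{eq:step}. We record it because it will handle the small primes.

\begin{corollary}\label{cor:vw}
If $X$ is as in Proposition~\ref{prop:quotient}, then $p^r\le b(X)^{p-1}$.
\end{corollary}

\begin{proof}
Take $F=X$. Then $P_B$ is a nonzero polynomial, and we let $T\to1$ in \eqref{eq:step}.
\end{proof}

\section{Twisted loops and the Tate construction}
\label{section:loops}

In this section $X$ is a finite dimensional free $G$-CW complex that is homotopy equivalent to a simply connected finite complex, and $H^j(X)=0$ for $j>N$. Let $M=X/G$. For $v\in G$ put
\[
L_v=\{\gamma:[0,1]\to X\mid\gamma(1)=v\gamma(0)\},\qquad M_v=L_v/G.
\]
The group $G$ acts on $L_v$ because it is abelian. Evaluation at $0$ gives fibrations $L_v\to X$ and $M_v\to M$ with fiber $\Omega X$. Thus $L_v$ is path connected and of finite type. The map $L_v\to M_v$ is pulled back from the covering $X\to M$, so $M_v$ is weakly equivalent to $(L_v)_{hG}$. The spaces $M_v$ are the components of the free loop space of $M$. Writing $1$ for the identity of $G$, the component of contractible loops is $M_1$.

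The $p$-fold iterate of any loop in $M$ is contractible. The next theorem expresses this fact in terms of Betti numbers.

\begin{theorem}\label{thm:loops}
For every integer $a\ge0$,
\[
\sum_{v\in G}b_{\le a}(M_v)\le b_{\le p(a+N)}(M_1).
\]
\end{theorem}

Since the loop space is infinite dimensional, we will truncate the homology of the path fibration before applying Smith theory. Let $\cD$ be the derived $\infty$-category of $\F_p$. A \emph{local system} on a space $Y$ is a functor $\cL:Y\to\cD$, and $C_*(Y;\cL)$ denotes its colimit. A fibration $E\to Y$ gives the local system $y\mapsto C_*(E_y)$, whose colimit is $C_*(E)$. We write $\tau_a$ for the truncation functor that kills homology above degree $a$. It applies pointwise to local systems and to complexes with a $C_p$-action. Any map to an object with no homology above degree $a$ factors through $\tau_a$ of its source. The fiber of $\cL\to\tau_a\cL$ has homology only above degree $a$, so the same holds for its colimit, and
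\begin{equation}\label{eq:truncate}
H_j(Y;\cL)\cong H_j(Y;\tau_a\cL)\qquad\text{for }j\le a.
\end{equation}

We need the following facts about the Tate construction $K^{tC_p}$ of a complex $K$ with a $C_p$-action.
\begin{enumerate}
\item[(T1)] The Tate construction is exact, and it vanishes on induced objects $\F_p[C_p]\otimes K$ \cite[Section I.3]{NikolausScholze}.
\item[(T2)] If $b(K)<\infty$, then $\dim H_0(K^{tC_p})\le b(K)$. Indeed, the Postnikov tower of $K$ and composition series of its homology build $K$ from $b(K)$ shifts of the trivial module, and $\F_p^{tC_p}$ has one dimensional homology in every degree.
\item[(T3)] The functor $\Theta:\cD\to\cD$ given by $\Theta(K)=(K^{\otimes p})^{tC_p}$ is exact, that is, it preserves finite colimits \cite[Proposition 2.2.3]{Lurie}; see also \cite[Proposition III.1.1]{NikolausScholze}.
\item[(T4)] If $f$ is a map between complexes with finite dimensional total homology, then $H_0(\Theta f)$ has the same rank as $H_*(f)$. Indeed, over a field $f$ is a direct sum of shifts of the identity of $\F_p$, of $\F_p\to0$, and of $0\to\F_p$, and $\Theta$ preserves finite sums and shifts.
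\end{enumerate}

Let $Z=(X\times X)/G$ and $Y=X^p/G$, with $C_p$ acting on $Y$ as in Section~\ref{section:powers}. There is a $C_p$-map
\[
q:Y\to Z^p,\qquad[x_0,\dots,x_{p-1}]\mapsto\bigl([x_0,x_1],[x_1,x_2],\dots,[x_{p-1},x_0]\bigr).
\]
For a local system $\cL$ on $Z$, the external power $\cL^{\boxtimes p}$ is a $C_p$-equivariant local system on $Z^p$. Hence
\[
\Phi(\cL)=C_*(Y;q^*\cL^{\boxtimes p})
\]
is a complex with a $C_p$-action, and it is functorial in $\cL$. Let $\cQ$ be the local system of the path fibration $X^{[0,1]}/G\to Z$, and define $\delta_v:M\to Z$ by $\delta_v[x]=[x,vx]$. The pullback of the path fibration along $\delta_v$ is $M_v\to M$, so
\begin{equation}\label{eq:twisted}
C_*(M;\delta_v^*\cQ)\simeq C_*(M_v).
\end{equation}

The next two lemmas describe the homology of $\Phi$ and its Tate construction.

\begin{lemma}\label{lemma:homology}
For every $a\ge0$, the complex $\Phi(\tau_a\cQ)$ has finite dimensional homology, concentrated in degrees $0\le j\le p(a+N)$. For $j\le a$ we have $H_j(\Phi(\tau_a\cQ))\cong H_j(M_1)$.
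\end{lemma}

\begin{proof}
The values of $q^*(\tau_a\cQ)^{\boxtimes p}$ have finite dimensional homology, in degrees from $0$ to $pa$. Since $\pi_1Y=G$ is a $p$-group, this local system has a finite filtration whose quotients are constant systems $\F_p[j]$ with $0\le j\le pa$. Proposition~\ref{prop:quotient}, applied to $X^p$, shows that $H_*(Y)$ is finite dimensional and vanishes above degree $pN$. This proves the first statement.

The pullback of $(X^{[0,1]}/G)^p\to Z^p$ along $q$ is the quotient by $G$ of the space of cyclic sequences of $p$ composable paths in $X$. Concatenation identifies it with $M_1$. So $\Phi(\cQ)\simeq C_*(M_1)$ by the K\"unneth theorem. The fiber of $\cQ^{\boxtimes p}\to(\tau_a\cQ)^{\boxtimes p}$ has homology only above degree $a$, and the second statement follows as in \eqref{eq:truncate}.
\end{proof}

\begin{lemma}\label{lemma:tate}
There is an equivalence, natural in $\cL$,
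\[
\Phi(\cL)^{tC_p}\simeq\bigoplus_{v\in G}\Theta\bigl(C_*(M;\delta_v^*\cL)\bigr).
\]
\end{lemma}

\begin{proof}
Up to $G$-homotopy equivalence, we may assume that $X$ is the realization of a finite dimensional simplicial set with a free $G$-action. Then $Y$ is obtained from its fixed set $Y^{C_p}$ by attaching free $C_p$-cells of bounded dimension. The skeletal filtration of the cofiber of
\[
C_*(Y^{C_p};q^*\cL^{\boxtimes p})\to\Phi(\cL)
\]
is therefore finite, and its quotients are induced. By (T1), this map induces an equivalence on Tate constructions.

A point $[x_0,\dots,x_{p-1}]$ is fixed exactly when there is a $v\in G$ with $x_{j+1}=vx_j$ for all $j$ modulo $p$. Such a $v$ is unique because $G$ acts freely, and every $v$ occurs because $v^p=1$. So $Y^{C_p}$ is the disjoint union of the images of the embeddings
\[
i_v:M\to Y,\qquad i_v[x]=[x,vx,\dots,v^{p-1}x].
\]
Since $[v^jx,v^{j+1}x]=[x,vx]$, the map $q\circ i_v$ is $\delta_v$ followed by the diagonal of $Z^p$. Hence $i_v^*q^*\cL^{\boxtimes p}$ is the pointwise tensor power $(\delta_v^*\cL)^{\otimes p}$, with $C_p$ permuting the factors.

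A connected finite dimensional CW complex is dominated by a finite complex if its fundamental group is finite and its universal cover has finitely generated integral homology \cite{Wall}. This applies to $M$. It follows that exact functors commute with colimits indexed by $M$, since the comparison map is a retract of the comparison map for a finite complex. Using this first for the Tate construction and then for $\Theta$, we obtain
\[
C_*\bigl(M;(\delta_v^*\cL)^{\otimes p}\bigr)^{tC_p}\simeq C_*\bigl(M;\Theta\circ\delta_v^*\cL\bigr)\simeq\Theta\bigl(C_*(M;\delta_v^*\cL)\bigr).
\]
All the maps used are natural in $\cL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
Let $d=p(a+N)$, and consider the equivariant map
\[
f:\Phi(\tau_d\cQ)\to\Phi(\tau_a\cQ).
\]
We estimate the rank of $H_0(f^{tC_p})$ in two ways.

By Lemma~\ref{lemma:homology}, the target of $f$ has no homology above degree $d$. So $f$ factors equivariantly through $\tau_d\Phi(\tau_d\cQ)$. By the same lemma, the total homology of this complex has dimension $b_{\le d}(M_1)$. Now (T2) shows that the rank is at most $b_{\le d}(M_1)$.

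On the other hand, the complexes $C_*(M;\delta_v^*\tau_j\cQ)$ have finite dimensional total homology, by the filtration argument in Lemma~\ref{lemma:homology}. So Lemma~\ref{lemma:tate} and (T4) show that the rank is the sum over $v\in G$ of the ranks of the maps
\[
H_*(M;\delta_v^*\tau_d\cQ)\to H_*(M;\delta_v^*\tau_a\cQ).
\]
By \eqref{eq:truncate} and \eqref{eq:twisted}, in each degree $j\le a$ this map is an isomorphism between copies of $H_j(M_v)$. The rank is therefore at least $\sum_vb_{\le a}(M_v)$.
\end{proof}

\section{Restrictions on the rank}
\label{section:restrictions}

We now take $X\simeq S^{n_1}\times\dots\times S^{n_k}$ to be a finite dimensional free $G$-CW complex with all $n_i\ge2$, and we assume that $r\ge k\ge1$. Put
\[
N=\sum_in_i,\qquad c=\min_in_i-1,\qquad\rho=\frac rk,\qquad\mu=1+\frac{2\lambda}\rho.
\]
Then $c\ge1$ and $\mu\le3\lambda$, and $N=\lambda k(c+1)\le2\lambda kc$. The Poincar\'e series of $X$ and of its loop space are
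\begin{equation}\label{eq:series}
P_X(T)=\prod_i(1+T^{n_i}),\qquad P_{\Omega X}(T)=\prod_i(1-T^{n_i-1})^{-1}.
\end{equation}

\begin{proposition}\label{prop:key}
With this notation,
\[
\left(\frac p{11\mu\log p}\right)^\rho\le900\,p\mu.
\]
\end{proposition}

We will bound the two sides of Theorem~\ref{thm:loops} at $a=10rc$. For $v\ne1$ the fibration $M_v\to M$ need not have a section, so we cannot use $H^*(M)$ to bound $H^*(M_v)$ from below. This is where Theorem~\ref{thm:lower} is needed.

\begin{lemma}\label{lemma:left}
For every $v\in G$,
\[
b_{\le10rc}(M_v)\ge\frac12\,e^{-2k}\left(\frac c{2\log p}\right)^r.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:serre} and \eqref{eq:series}, for $0<S<1$ we have
\begin{equation}\label{eq:fiber}
P_{L_v}(S)\le P_X(S)P_{\Omega X}(S)\le\left(\frac{1+S^c}{1-S^c}\right)^k.
\end{equation}
Let $T=p^{-1/c}$. For $0\le x\le1/2$ we have $\log\frac{1+x}{1-x}\le2(x+x^2)$. The integers $p^j$ and $2p^j$, for $j\ge0$, are all distinct. Hence
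\[
\sum_{j\ge0}\log P_{L_v}\bigl(T^{p^j}\bigr)\le2k\sum_{j\ge0}\bigl(p^{-p^j}+p^{-2p^j}\bigr)\le2k\sum_{n\ge1}p^{-n}=\frac{2k}{p-1}.
\]
Applying \eqref{eq:lower} to $F=L_v$ gives
\begin{equation}\label{eq:whole}
P_{M_v}(T)\ge e^{-2k}(1-T^2)^{-r}.
\end{equation}

Next we bound the contribution of the degrees above $10rc$. Let $S=\sqrt T$. Since $S^c\le3^{-1/2}$, \eqref{eq:fiber} gives $P_{L_v}(S)\le4^k\le4^r$. We also have $1-T^2=1-S^4\le4(1-S)$ and $S^{10rc}=p^{-5r}\le243^{-r}$. Lemma~\ref{lemma:serre}, applied to the Borel fibration of $L_v$, now shows that
\[
\sum_{j>10rc}b_j(M_v)T^j\le S^{10rc}P_{M_v}(S)\le\frac{S^{10rc}P_{L_v}(S)}{(1-S)^r}\le\left(\frac{16}{243}\right)^r(1-T^2)^{-r}.
\]
As $243/16>2e^2$ and $r\ge k\ge1$, this is at most half of the right side of \eqref{eq:whole}. Therefore
\[
b_{\le10rc}(M_v)\ge\sum_{j\le10rc}b_j(M_v)T^j\ge\frac12\,e^{-2k}(1-T^2)^{-r}.
\]
The lemma follows because $1-T^2\le2\log(1/T)=(2\log p)/c$.
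\end{proof}

\begin{lemma}\label{lemma:right}
For $d=p(10rc+N)$ we have
\[
b_{\le d}(M_1)\le2^k(ec\mu)^r(10ep\rho\mu)^k.
\]
\end{lemma}

\begin{proof}
Since $\pi_1M=G$, Lemma~\ref{lemma:serre} applies to $M_1\to M$ and gives $b_{\le d}(M_1)\le b(M)\,b_{\le d}(\Omega X)$. We estimate both factors using $\binom nj\le(en/j)^j$.

We have $(N+r)/r\le1+2\lambda c/\rho\le c\mu$. So Proposition~\ref{prop:quotient} gives $b(M)\le2^k(ec\mu)^r$.

By \eqref{eq:series}, $b_{\le d}(\Omega X)$ is at most the number of monomials in $k$ variables of degree at most $d/c$. Thus
\[
b_{\le d}(\Omega X)\le\binom{\lfloor d/c\rfloor+k}k\le e^k\left(1+\frac d{ck}\right)^k.
\]
Finally, $1+d/(ck)\le1+p(10\rho+2\lambda)\le p(10\rho+20\lambda)=10p\rho\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Theorem~\ref{thm:loops} and Lemmas~\ref{lemma:left} and~\ref{lemma:right} give
\[
p^r\cdot\frac12\,e^{-2k}\left(\frac c{2\log p}\right)^r\le2^k(ec\mu)^r(10ep\rho\mu)^k.
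\]
The factor $c^r$ cancels, which is why the size of the dimensions plays no role. Taking $k$th roots, we find
\[
\left(\frac p{2e\mu\log p}\right)^\rho\le40e^3\,p\rho\mu.
\]
The proposition follows from $\rho\le2^\rho$, $4e<11$, and $40e^3<900$.
\end{proof}

\section{The linear bound}
\label{section:linear}

Circle factors can be removed by passing to the universal cover. As in \cite{AdemBrowder}, we first restrict to the subgroup that acts trivially on the fundamental group.

\begin{lemma}\label{lemma:circles}
Let $X$ be a connected free $G$-CW complex with $\pi_1X\cong\Z^l$. Then some subgroup of $G$ of rank at least $r-lp/(p-1)$ acts freely and cellularly on the universal cover of $X$.
\end{lemma}

\begin{proof}
Consider the extension $0\to\Z^l\to\pi_1(X/G)\to G\to1$. Every nontrivial irreducible rational representation of $G$ has dimension $p-1$ and kernel of index $p$. So the kernel $K$ of the action of $G$ on $\Z^l$ has rank at least $r-l/(p-1)$.

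Over $K$ the extension is central, and its class lies in $H^2(K;\Z^l)\cong\operatorname{Hom}(K,(\Q/\Z)^l)$. This isomorphism is natural in $K$, so the extension splits over the kernel $G'$ of the corresponding homomorphism. The image of that homomorphism has rank at most $l$, so $G'$ has rank at least $r-l/(p-1)-l$. A splitting makes $G'$ a group of deck transformations of the universal cover of $X/G$, which is also the universal cover of $X$.
\end{proof}

We can now put the estimates together.

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime, and let $X$ be a finite dimensional free $(\Z/p)^r$-CW complex homotopy equivalent to $S^{n_1}\times\dots\times S^{n_k}$, with all $n_i\ge1$. Then
\begin{equation}\label{eq:uniform}
r\le 23\sqrt\lambda\,k.
\end{equation}
If $p>33\lambda\log p$, then also
\begin{equation}\label{eq:sharp}
r\le\frac{\log p+\log(2700\lambda)}{\log p-\log(33\lambda\log p)}\,k.
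\end{equation}
\end{theorem}

\begin{proof}
The coefficients of $k$ in \eqref{eq:uniform} and \eqref{eq:sharp} are both at least $p/(p-1)$. For the second, note that it exceeds $1+1/\log p$ and that $\log p\le p-1$. The universal cover of $X$ is finite dimensional and homotopy equivalent to the product of those spheres with $n_i\ge2$, and it has the same $\lambda$. If there are no such spheres, then it is contractible and admits no free action of $\Z/p$. By Lemma~\ref{lemma:circles} we may therefore assume that all $n_i\ge2$. We may also assume that $r\ge k$, so that Section~\ref{section:restrictions} applies.

Since $\mu\le3\lambda$, Proposition~\ref{prop:key} gives
\[
\left(\frac p{33\lambda\log p}\right)^\rho\le2700\lambda p.
\]
Taking logarithms proves \eqref{eq:sharp}.

For \eqref{eq:uniform}, suppose that $\rho>23\sqrt\lambda$, and put $x=p/(11\mu\log p)$. If $x\le e$, then $p/\log p<30\mu$. Corollary~\ref{cor:vw} says that $p^r\le2^{k(p-1)}$, so
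\[
\rho\le\frac{(p-1)\log2}{\log p}<21\mu=21+\frac{42\lambda}\rho<21+2\sqrt\lambda\le23\sqrt\lambda,
\]
which is a contradiction.

Now let $x>e$. From $\log p\le\sqrt p$ we get $\sqrt p\le p/\log p=11\mu x$. Proposition~\ref{prop:key} then gives
\[
e^{\rho-2}\le x^{\rho-2}\le900\cdot121\,\mu^3<e^{12}(3\lambda)^3.
\]
Hence $\rho<18+3\log\lambda\le21\sqrt\lambda$, which is again a contradiction.
\end{proof}

The rank of a finite group is the largest $r$ for which it contains $(\Z/p)^r$ for some prime $p$. Because \eqref{eq:uniform} does not involve $p$, it bounds this rank.

\begin{corollary}
A finite group that acts freely and cellularly on a finite CW complex homotopy equivalent to $S^{n_1}\times\dots\times S^{n_k}$, with all $n_i\ge1$, has rank at most $23\sqrt\lambda\,k$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} covers the odd primes. By \cite{VandeBogert}, a free action of $(\Z/2)^r$ on such a complex has $r\le k$.
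\end{proof}

\section{Some comments on other spaces and on the conjecture}
\label{section:comments}

The product structure entered Section~\ref{section:restrictions} only through \eqref{eq:series}, and coefficientwise upper bounds there are enough. These bounds hold whenever $X$ is homotopy equivalent to the top of a tower of fibrations $X_k\to\dots\to X_0=*$ with fibers $S^{n_i}$, where all $n_i\ge2$. To see this, apply Lemma~\ref{lemma:serre} to the tower and to its loop tower. The first has simply connected bases. The second consists of principal fibrations with connected fibers, so its monodromy is also trivial. Theorem~\ref{thm:main} therefore holds for all such spaces.

For example, the Stiefel manifold $U(n)/U(n-k)$ is built in this way from spheres of dimensions $2(n-k)+1,\dots,2n-1$. If $k\le n/2$, then $\lambda\le3/2$. So any free cellular action of $(\Z/p)^r$ on it, with $p$ odd, has $r\le29k$.

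Two things separate Theorem~\ref{thm:main} from the rank conjecture. First, Lemmas~\ref{lemma:left} and~\ref{lemma:right} lose factors that are exponential in $k$ and $r$. These are small next to $p^{\varepsilon k}$ when $p$ is large, but for a fixed prime they leave a constant greater than $1$. Second, Lemma~\ref{lemma:left} is governed by the smallest sphere and Lemma~\ref{lemma:right} by the total dimension, and this is the source of $\lambda$. We do not know whether $r\le Ck$ holds with an absolute constant $C$ when the dimensions are unrestricted.

\begin{thebibliography}{99}

\bibitem{AdemBrowder}
A. Adem and W. Browder, \emph{The free rank of symmetry of $(S^n)^k$}, Invent. Math. \textbf{92} (1988), 431--440.

\bibitem{AdemDavis}
A. Adem and J. F. Davis, \emph{Topics in transformation groups}, Handbook of Geometric Topology, North-Holland, 2002, 1--54.

\bibitem{Carlsson}
G. Carlsson, \emph{On the rank of abelian groups acting freely on $(S^n)^k$}, Invent. Math. \textbf{69} (1982), 393--400.

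\bibitem{Conner}
P. E. Conner, \emph{On the action of a finite group on $S^n\times S^n$}, Ann. of Math. (2) \textbf{66} (1957), 586--588.

\bibitem{Hanke}
B. Hanke, \emph{The stable free rank of symmetry of products of spheres}, Invent. Math. \textbf{178} (2009), 265--298.

\bibitem{Heller}
A. Heller, \emph{A note on spaces with operators}, Illinois J. Math. \textbf{3} (1959), 98--100.

\bibitem{Kaledin}
D. Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. \textbf{4} (2008), 785--875.

\bibitem{LipshitzTreumann}
R. Lipshitz and D. Treumann, \emph{Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double branched covers}, J. Eur. Math. Soc. \textbf{18} (2016), 281--325.

\bibitem{Lurie}
J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, preprint, 2011.

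\bibitem{NikolausScholze}
T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem{OkutanYalcin}
O. B. Okutan and E. Yal\c{c}{\i}n, \emph{Free actions on products of spheres at high dimensions}, Algebr. Geom. Topol. \textbf{13} (2013), 2087--2099.

\bibitem{Smith}
P. A. Smith, \emph{Permutable periodic transformations}, Proc. Nat. Acad. Sci. U.S.A. \textbf{30} (1944), 105--108.

\bibitem{Steenrod}
N. E. Steenrod and D. B. A. Epstein, \emph{Cohomology operations}, Ann. of Math. Studies 50, Princeton University Press, 1962.

\bibitem{VandeBogert}
K. VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, preprint, 2026, arXiv:2607.22844.

\bibitem{Wall}
C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. (2) \textbf{81} (1965), 56--69.

\bibitem{Geodesics}
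\emph{Infinitely many closed geodesics on manifolds with finite fundamental group}, preprint, 2026, arXiv:2612.19995.

\end{thebibliography}

\end{document}
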